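\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]

\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\newcommand{\proof}{\smallskip\noindent{\it Proof.} }
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}\medskip}

\title{Betti numbers of $p$-adic congruence covers\\ converge at a polynomial rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
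\maketitle

\begin{abstract}
We prove that the normalized rational and mod-$p$ Betti numbers of the
covers given by arbitrary open subgroups of a compact $p$-adic group with
simple Lie algebra and no finite normal subgroups converge with a power
saving. This extends the Calegari--Emerton power saving for Betti numbers
from principal congruence subgroups to all congruence subgroups whose level
is a power of a fixed prime.
\end{abstract}

\section{Introduction}
The basic theorem on Betti numbers of finite covers is due to L\"uck
\cite{Lueck}: in a tower of regular covers, the Betti numbers divided by
the degree converge to $L^2$-Betti numbers. Elek \cite{Elek} showed that
neither a tower nor regularity is needed. The rational Betti numbers per
vertex converge along any locally convergent sequence of bounded degree
complexes, and so they can be estimated by sampling. Both proofs rest on
the fact that a non-zero integer determinant cannot be small. This gives
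only logarithmic control of the small eigenvalues, and it gives no
convergence modulo a fixed prime.

Here we consider the covers defined by congruence conditions at a prime
$p$. Most of them are not regular, the standard example being
$\Gamma_0(p^m)\subset SL_n(\Z)$. Do their normalized Betti numbers converge
at a polynomial rate? Do their normalized mod-$p$ Betti numbers have the
same limit as those of the regular covers? We answer both questions in the
affirmative.

Let $X$ be a finite connected simplicial complex, $G$ a compact $p$-adic
analytic group of dimension $d\geq 1$ with Lie algebra $\fg$, and
$\phi:\pi_1(X)\to G$ a homomorphism with dense image. An open subgroup
$U\leq G$ defines a connected cover $X_U$ of degree $[G:U]$. Throughout, $E$
is a finite extension of $\Q_p$ or of $\F_p$, and representations are
continuous and finite dimensional. We write $b_i(Y;V)=\dim H_i(Y;V)$. Let
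$G_0>G_1>\dots$ be the principal congruence subgroups of $G$ (see Section
\ref{sgroups}) and put
$$\beta_i(E):=\lim_{m\to\infty}\frac{b_i(X_{G_m};E)}{[G:G_m]}\,.$$
In characteristic zero, L\"uck's theorem identifies this limit with the
$L^2$-Betti number of the cover belonging to $\ker\phi$. In characteristic
$p$ it is the mod-$p$ $L^2$-Betti number of \cite{BLLS}.

\begin{theorem}\label{t1}
Suppose that $\fg$ is simple and that $G$ has no non-trivial finite normal
subgroup. There exist $\delta>0$, depending only on $p$ and $d$, and $C>0$
with the following properties.
\begin{enumerate}
\item[(a)] For every open subgroup $U\leq G$ and every non-zero
representation $V$ of $U$ over $E$,
$$\left|\frac{b_i(X_U;V)}{\dim V}-\beta_i(E)\,[G:U]\right|
\leq C\,[G:U]^{1-\delta}\,.$$
\item[(b)] For every irreducible complex representation $\pi$ of $G$,
$$|b_i(X;\pi)-\beta_i(\Q_p)\dim\pi|\leq C\,(\dim\pi)^{1-\delta}\,.$$
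\end{enumerate}
\end{theorem}
The choices $V=\Q_p$ and $V=\F_p$ give the rational and the mod-$p$ Betti
numbers of $X_U$. For a general Lie algebra we prove the following.

\begin{theorem}\label{t2}
Suppose that $G$ has no non-trivial finite normal subgroup. Let $H\leq G$
be a closed subgroup whose Lie algebra contains no non-zero ideal of $\fg$.
There exist $\alpha>0$, depending only on $p$ and $d$, and $C>0$ such that
for every $m\geq 0$ and every open subgroup $U\leq HG_m$,
$$\left|\frac{b_i(X_U;E)}{[G:U]}-\beta_i(E)\right|\leq C\,p^{-\alpha m}\,.$$
In particular, the normalized mod-$p$ Betti numbers converge to
$\beta_i(\F_p)$ along every descending chain of open subgroups with
intersection $H$.
\end{theorem}
The conditions on the Lie algebras cannot be dropped. Take
$X=S^1\times(S^1\vee S^1)$ and $G=\Z_p^2$, and send the three circles to
$(1,0)$, $(0,1)$, $(0,1)$. Then $\beta_1=0$, while the subgroup
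$\Z_p\times p^m\Z_p$ gives $b_1=p^m+2$.

\begin{corollary}\label{c1}
Let $\mathbf G$ be a simply connected, absolutely almost simple group over
a number field $F$, with $\mathbf G(F\otimes\R)$ non-compact. Let $\Gamma$
be an arithmetic subgroup and $\fp$ a prime of $F$. If
$\mathbf G(F\otimes\R)$ has discrete series, assume that $i$ is not half
the dimension of its symmetric space. Then there are $C,\delta>0$ such that
$$\dim H^i(\Gamma\cap U;\Q)\leq C\,[\Gamma:\Gamma\cap U]^{1-\delta}$$
for every compact open subgroup $U\leq\mathbf G(F_\fp)$.
\end{corollary}
For $n\geq 3$ this applies in every degree to all congruence subgroups of
$SL_n(\Z)$ of $p$-power level.

Combining Theorem \ref{t1} with the determinant argument, we also obtain a
mod-$p$ form of Elek's theorem which is uniform in $p$. Given
$\phi:\pi_1(X)\to GL_n(\Z)$, call a cover {\it of $p$-power level} if it is
$X_U$ for an open subgroup $U$ of the closure of the image in $GL_n(\Z_p)$.

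\begin{theorem}\label{t3}
Suppose that the Zariski closure of the image of
$\phi:\pi_1(X)\to GL_n(\Z)$ is connected and absolutely simple, with trivial
centre. For every $\ep>0$ there is a tester which, given any prime $p$ and
any cover $Y$ of $p$-power level, estimates $b_i(Y;\F_p)$ divided by the
number of vertices of $Y$ to within $\ep$, with probability at least
$1-\ep$. The number of vertices it inspects is bounded independently of $p$
and $Y$.
\end{theorem}

Let us compare these statements with earlier work. For $U=G_m$ the power
saving is due to Calegari and Emerton \cite{CE1,CE2}, and for general $X$ to
Bergeron, Linnell, L\"uck and Sauer \cite{BLLS}. It comes from a theorem of
Harris \cite{Harris}. Marshall \cite{M1} handled the non-normal subgroups
built from the diagonal torus and the Borel subgroup in products of $SL_2$,
and later adapted his method to $GL_3/\Q$ \cite{M2}. Hu \cite{Hu} improved
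the exponent for $GL_2$. For arbitrary congruence subgroups, local
convergence is known \cite{ABB,FL}, and it gives the rational Betti numbers
up to $o(\mbox{index})$. The trace formula improves this to a power saving
for non-tempered cohomology \cite{SX,ABB}, but not for tempered cohomology,
such as the cuspidal cohomology of $SL_n$. To our knowledge, Corollary
\ref{c1} was open even for the groups $\Gamma_0(p^m)\subset SL_n(\Z)$ with
general $n$, and the mod-$p$ statement of Theorem \ref{t2} was open even
without a rate.

We compare an arbitrary cover with model complexes
whose Betti numbers are understood. The determinant argument supplies the
main term in characteristic zero and, with the tester of \cite{Elek},
handles all large primes in Theorem
\ref{t3}. At a fixed prime we use integrality to reduce modulo $p$, and the
comparison is made by a new inequality, Proposition \ref{step}. The idea of
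playing a subgroup against its conjugates and finishing with Harris's
theorem is Marshall's. Approximating an open subgroup by a subalgebra
through a gap in its elementary divisors is an idea of Finis and Lapid
\cite{FL}. The passage from Betti numbers to torsion modules follows
\cite{CE1,BLLS}.

Our exponent is very small and depends on $p$. Where the results of
Marshall and Hu apply, their exponents are much better. We prove no power
saving as $p\to\infty$, and no convergence modulo a fixed prime other than
$p$.

\section{The open subgroups of a $p$-adic group}\label{sgroups}
We use the following standard facts \cite[Chapters 4, 6, 8, 9]{DDMS}. The
group $G$ has an open normal uniform pro-$p$ subgroup $G_0$ whose Lie
lattice $L\cong\Z_p^d$ satisfies $[L,L]\subset p^3L$. We identify $G_0$ with
$L$ by the logarithm. Then $x^t=tx$, conjugation by $y\in G_0$ is
$\exp(\ad y)$, and conjugation by any element of $G$ is a Lie automorphism
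of $L$. The subgroup $G_m:=p^mL$ is normal in $G$, and its cosets in $G_0$
are its additive cosets.

The product is given by the Campbell--Hausdorff series, whose term of degree
$\nu$ is a combination of brackets with coefficients in
$p^{-2(\nu-1)}\Z_p$. This has the following consequence.
\begin{itemize}
\item[$(*)$] If $P\subset L$ is an open submodule and
$[P,P]\subset p^{s+2}P$ with $s\geq 1$, then $P$ is a subgroup of $G_0$, and
$P\to P/p^sP$ is a homomorphism onto the additive group $P/p^sP$.
\end{itemize}

By a {\it summand} we mean a direct summand of the $\Z_p$-module $L$. Let
$c\geq 1$. A summand $\fa$ is {\it $c$-admissible} if there is no non-zero
summand $\fb$ such that
$$\fb\subset\fa+p^cL\quad\mbox{and}\quad[L,\fb]\subset\fb+p^cL\,.$$
Thus $0$ is $c$-admissible and $L$ is not. If $\fa$ is $c$-admissible, then
so is every summand contained in $\fa+p^cL$. An open subgroup $U\leq G_0$ is
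{\it $(c,m)$-thin} if $U\subset\fa+p^mL$ for some $c$-admissible $\fa$. This
property is invariant under conjugation by $G$.

An open subgroup need not be a Lie subalgebra, but its span is close to one.
\begin{lemma}\label{span}
There is an integer $c_0=c_0(p,d)\geq 0$ such that for every open subgroup
$U\leq G_0$, with $\Z_p$-span $\Lambda\subset L$, the following hold.
\begin{enumerate}
\item[(a)] $[\Lambda,\Lambda]\subset p^{-c_0}\Lambda$.
\item[(b)] If $\Lambda\supset p^mL$, then $U\supset G_{2m}$.
\end{enumerate}
\end{lemma}
\proof
(a) Let $x\in U$ and $T=\exp(\ad x)-1$. Conjugation by $x$ preserves $U$, so
$T\Lambda\subset\Lambda$. As $TL\subset pL$, the Cayley--Hamilton theorem
gives $T^d\in p\Z_p[T]$. Hence
$T^\nu\Lambda\subset p^{\lfloor\nu/d\rfloor}\Lambda$. Choose $c_0\geq 0$
with $c_0\geq v_p(\nu)-\lfloor\nu/d\rfloor$ for all $\nu\geq 1$. Then
$\ad x=\sum_{\nu\geq 1}(-1)^{\nu-1}T^\nu/\nu$ maps $\Lambda$ into
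$p^{-c_0}\Lambda$, and (a) follows by linearity in $x$.

(b) Let $n\geq 2m$ and $z\in p^nL$. Write $z=\sum t_lx_l$ with $x_l\in U$ and
$t_l\in p^{n-m}\Z_p$. The elements $t_lx_l$ lie in $U\cap p^{n-m}L$. By $(*)$
with $P=p^{n-m}L$ and $s=n-m+1$, their product is congruent to $z$ modulo
$p^{2(n-m)+1}L\subset p^{n+1}L$. So $U\cap G_n$ maps onto $G_n/G_{n+1}$ for
every $n\geq 2m$. Since $U$ is open, it contains $G_{2m}$.\qed

\begin{propo}\label{thin}
\begin{enumerate}
\item[(a)] If $\fg$ is simple, there is a $c$ such that every open subgroup
$U\leq G_0$ is $(c,m)$-thin for some $m$ with $p^{2dm}\geq[G_0:U]$.
\item[(b)] If $H$ is as in Theorem \ref{t2}, there is a $c$ such that
$U\cap G_0$ is $(c,m)$-thin for every $m$ and every open $U\leq HG_m$.
\end{enumerate}
\end{propo}
\proof
(a) We claim that for some $c$ all proper summands are $c$-admissible.
Otherwise there are summands $\fb_c\neq 0,L$ with
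$[L,\fb_c]\subset\fb_c+p^cL$ for every $c$. The Grassmannians of $L$ are
compact, so a subsequence converges. Its limit spans a non-zero proper ideal
of $\fg$, which is impossible.

Now choose a basis $e_1,\dots,e_d$ of $L$ such that the span of $U$ has
basis $p^{a_1}e_1,\dots,p^{a_d}e_d$, where $a_1\leq\dots\leq a_d$. Put
$m=a_d$. Then $U\subset\langle e_1,\dots,e_{d-1}\rangle+p^mL$, and
$[G_0:U]\leq p^{2dm}$ by Lemma \ref{span}(b).

(b) Let $\fa$ be the intersection of $L$ with the Lie algebra of $H$. If
$\fa$ were not $c$-admissible for any $c$, the same compactness argument
would give a non-zero ideal inside $\Q_p\fa$. Every $x\in H\cap G_0$ lies in
$\fa$, because $\Z_px\subset H$. Therefore
$U\cap G_0\subset(H\cap G_0)G_m\subset\fa+p^mL$.\qed

\section{Betti numbers, determinants and Iwasawa modules}
We first record the determinant argument in its well-known $p$-adic form.
\begin{lemma}\label{det}
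There is a constant $C_X$ such that for every prime $p$ and every cover
$Y\to X$ of finite degree $N$,
$$0\leq b_i(Y;\F_p)-b_i(Y;\Q)\leq\frac{C_X N}{\log p}\,.$$
\end{lemma}
\proof
Suppose that the boundary matrix $\partial_i$ of $Y$ has rank $r$ over $\Q$
and rank $r-e$ over $\F_p$. Then $e\geq 0$, and $p^e$ divides every
$r\times r$ minor. One of these minors is non-zero. The columns have length
$\sqrt{i+1}$, so Hadamard's inequality gives $p^e\leq(i+1)^{r/2}$. Here $r$
is at most $N$ times the number of $i$-simplices of $X$. The difference of
the two Betti numbers is the sum of the numbers $e$ for $\partial_i$ and
$\partial_{i+1}$.\qed

Let $R=\Z_p[[G]]$ if $E$ has characteristic zero, and $R=\F_p[[G]]$
otherwise. Let $R_0\subset R$ be the corresponding algebra of $G_0$. Both
rings are Noetherian, $R_0$ is a domain \cite[Chapter 7]{DDMS}, and $R$ is a
crossed product of $R_0$ with $G/G_0$. All modules over them will be
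finitely generated right modules. The rank of an $R_0$-module is its
dimension after tensoring with the skew field of fractions. The module is
{\it torsion} if this rank is zero. For an $R$-module $M$ we let $\rk M$ be
its $R_0$-rank divided by $[G:G_0]$. This is additive on exact sequences.

We write $M\otimes_UV$ for the tensor product over the completed group
algebra of $U$, and $M_U$ for the coinvariants. Let $r_i$ be the number of
$i$-simplices of $X$. Through $\phi$, the chain complex of the universal
cover gives maps $\partial_i:R^{r_i}\to R^{r_{i-1}}$. Put
$M_i=\coker\partial_i$. For a representation $V$ of $G$ over $E$, right
exactness of the tensor product gives
\begin{equation}\label{betti}
b_i(X;V)=\dim(M_i\otimes_GV)+\dim(M_{i+1}\otimes_GV)-r_{i-1}\dim V\,.
\end{equation}
We need two results from the literature.
\begin{itemize}
\item (Harris \cite{Harris}; see \cite[Theorem 2.1]{BLLS}.) If $M$ is a
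torsion $\F_p[[G_0]]$-module, then $\dim M_{G_m}=O(p^{(d-1)m})$.
\item (Ardakov and Brown \cite[Theorem A]{AB}.) If $G$ has no non-trivial
finite normal subgroup, then $\F_p[[G]]$ is a prime ring.
\end{itemize}

For an $\F_p[[G_0]]$-module $M$ and an open subgroup $U\leq G_0$ define
$$\sigma(U)=\sigma_M(U):=\frac{\dim M_U}{[G_0:U]}\,.$$
Subgroups that are conjugate in $G_0$ have the same value of $\sigma$.
\begin{lemma}\label{sub}
Let $V$ be a representation of $U$ over a finite field of characteristic
$p$, and let $V'$ be a subquotient of $V$. Then
$$\dim(M\otimes_UV)\leq\dim(M\otimes_UV')+(\dim V-\dim V')\dim M_U\,.$$
For open subgroups $U'\leq U\leq G_0$ we have
\begin{equation}\label{mono}
\sigma(U')\leq\sigma(U)\leq[U:U']\,\sigma(U')\,.
\end{equation}
\end{lemma}
\proof
Since $U$ is a pro-$p$ group, $V$ has a filtration in which one quotient is
$V'$ and the others are trivial of dimension one. By right exactness,
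$\dim(M\otimes_U\,\cdot\,)$ is subadditive on short exact sequences. This
proves the first claim. Taking $V=\F_p[U/U']$ and $V'=0$, so that
$M\otimes_UV=M_{U'}$, gives the left half of (\ref{mono}). The right half
holds because $M_U$ is a quotient of $M_{U'}$.\qed

\section{Functions invariant under graphs}
The next lemma is an inversion formula for a Radon transform in
characteristic $p$. Its proof uses only binomial coefficients.

Let $A_1$ be a finite abelian group, let $A_2=(\Z/p^d)^e$ with $e\leq d$, and
let $\psi:A_1\to A_2$ be a homomorphism. Put $A=A_1\oplus A_2$. For
$t\in\Z/p^d$ let $W_t$ be the space of functions $A\to\F_p$ that are
invariant under translation by the graph
$$D_t:=\{(x,t\psi(x)):x\in A_1\}\,.$$
Let $W'$ be the space of functions invariant under
$D':=\psi^{-1}(pA_2)\oplus A_2$.
\begin{lemma}\label{radon}
$W'\subset\sum_tW_t$.
\end{lemma}
\proof
Fix $a_1,\dots,a_e\in\{0,\dots,p-1\}$. Put $n_l=a_lp^{l-1}$ and
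$n=\sum_ln_l$, and define
$$f(z)=\prod_{l=1}^e\binom{z_l}{n_l}\qquad(z\in\Z^e)\,.$$
Since $n_l<p^d$, the residue of $f(z)$ modulo $p$ depends only on $z$ modulo
$p^d$. For $z,u\in\Z^e$, the function $t\mapsto f(z-tu)$ is a rational
polynomial of degree at most $n$, and its coefficient of $t^n$ is
$(-1)^n\prod_lu_l^{n_l}/n_l!$. Taking the $n$-th difference gives
$$\sum_{t=0}^n(-1)^t\binom ntf(z-tu)
=\frac{n!}{n_1!\cdots n_e!}\prod_{l=1}^eu_l^{n_l}\,.$$
There are no carries when the $n_l$ are added in base $p$, so the
multinomial coefficient is prime to $p$. Also
$u_l^{n_l}\equiv u_l^{a_l}\pmod p$.

The function $(x,z)\mapsto f(z-t\psi(x))\bmod p$ belongs to $W_t$. Hence
$\sum_tW_t$ contains the function
$(x,z)\mapsto\prod_l\psi(x)_l^{a_l}\bmod p$. These monomials span all
functions of $\psi(x)\bmod p$, and these are exactly the elements of
$W'$.\qed

From now on $\theta:=p^{-d(d+1)}$.
\begin{propo}\label{step}
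Let $M$ be an $\F_p[[G_0]]$-module. Let $P\leq G_0$ be an open subgroup with
a continuous surjective homomorphism $P\to A$, and let $P_t$ and $P'$ be the
preimages of $D_t$ and $D'$. If all the $P_t$ are conjugate in $G_0$, then
$$\sigma(P_0)\leq\theta\,\sigma(P')+(1-\theta)\,\sigma(P)\,.$$
\end{propo}
\proof
As representations of $P$ we have $W_t\cong\F_p[P/P_t]$ and
$W'\cong\F_p[P/P']$. By Lemma \ref{radon}, $W'$ is a subquotient of the
external direct sum $W=\bigoplus_tW_t$. Since the $P_t$ are conjugate,
$$\frac{\dim(M\otimes_PW)}{[G_0:P]}=\sigma(P_0)\dim W\,,\qquad
\frac{\dim(M\otimes_PW')}{[G_0:P]}=\sigma(P')\dim W'\,.$$
Lemma \ref{sub} now gives the required inequality with
$\theta'=\dim W'/\dim W$ in place of $\theta$. We have
$\dim W=p^{d+de}$, so $\theta'\geq\theta$. As $\sigma(P')\leq\sigma(P)$,
replacing $\theta'$ by $\theta$ can only increase the right hand side.\qed

\section{The decay of coinvariants}
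The following proposition is the technical core of the paper.
\begin{propo}\label{decay}
There is an $\alpha=\alpha(p,d)>0$ with the following property. For every
torsion $\F_p[[G_0]]$-module $M$ and every $c\geq 1$ there is a $C$ such that
$$\sigma_M(U)\leq C\,p^{-\alpha m}$$
for every $m\geq 0$ and every $(c,m)$-thin subgroup $U$.
\end{propo}
We first construct subgroups to which Proposition \ref{step} applies. Put
$j=d+2$. Fix $\eta\in L$, an integer $q\geq j$, and a summand $\fh$ such that
\begin{equation}\label{approx}
[\fh,\fh]\subset\fh+p^qL\,.
\end{equation}
For $0\leq i\leq q$ and $j\leq n\leq q$ define
$$\fh_i:=\{x\in\fh:[\eta,x]\in\fh+p^iL\}\,,\qquad
P(i,n):=p^j\fh_i+p^nL\,.$$
Note that $p^i\fh\subset\fh_i$ and $\fh_0=\fh$.

\begin{lemma}\label{walk}
Each $P(i,n)$ is an open subgroup of $G_0$. Write $\sigma(i,n)$ for
$\sigma(P(i,n))$. If $2i+j+d\leq n\leq q-d$, then
$$\sigma(i,n+d)\leq\theta\,\sigma(i+1,n)+(1-\theta)\,\sigma(i,n)\,.$$
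\end{lemma}
\proof
Let $x,x'\in\fh_i$. By (\ref{approx}) and the Jacobi identity,
$$[\eta,[x,x']]=[[\eta,x],x']+[x,[\eta,x']]\in\fh+p^iL\,.$$
Write $[x,x']=x''+p^qz$ with $x''\in\fh$ and $z\in L$. Since $i\leq q$, it
follows that $x''\in\fh_i$. Thus $[\fh_i,\fh_i]\subset\fh_i+p^qL$. For
$P=P(i,n)$ this gives
$$[P,P]\subset p^{2j}\fh_i+p^{n+j}L=p^{d+2}P\,.$$
By $(*)$, $P$ is a subgroup and $P\to A:=P/p^dP$ is a homomorphism.

Now assume $2i+j+d\leq n\leq q-d$, and choose a complement
$L=\fh\oplus\fm$. Then $P=p^j\fh_i\oplus p^n\fm$. Sending $p^jx+p^nz$ to the
class of $(x,z)$ identifies $A$ with $A_1\oplus A_2$, where
$$A_1=\fh_i/p^d\fh_i\,,\qquad A_2=\fm/p^d\fm\,.$$
For $x\in\fh_i$ write
$$[\eta,x]=\lambda(x)+p^i\psi(x)\,,\qquad
\lambda(x)\in\fh,\quad\psi(x)\in\fm\,.$$
The linear map $\psi$ induces a homomorphism $A_1\to A_2$. Moreover,
$\psi(x)\in p\fm$ if and only if $x\in\fh_{i+1}$. In the notation of
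Proposition \ref{step} we therefore have
$$P_0=P(i,n+d)\,,\qquad P'=P(i+1,n)\,.$$

It remains to show that $P_t$ is conjugate to $P_0$ for every integer $t$.
Let $y=tp^{n-i-j}\eta$. The operators $(\ad\eta)^\nu/\nu!$ preserve $L$, so
for $x\in\fh_i$,
$$\exp(\ad y)(p^jx)\in
p^jx+tp^n\psi(x)+tp^{n-i}\lambda(x)+p^{2n-2i-j}L\,.$$
The inequality $n\geq 2i+j+d$ gives
$$p^{n-i}\fh\subset p^{j+d}\fh_i\subset p^dP\,,\qquad
p^{2n-2i-j}L\subset p^{n+d}L\subset p^dP\,.$$
Hence the conjugate of $p^jx$ lies in $P$ and has image $(x,t\psi(x))$ in
$A$. Conjugation is linear and preserves $p^{n+d}L$, so
$yP_0y^{-1}\subset P_t$. Both groups have index $[G_0:P]\,|A_2|$ in $G_0$,
so they are equal. Proposition \ref{step} applies.\qed

Each use of the lemma gives up $d$ steps of depth transversal to $\fh$. With
probability $\theta$, it gains one step of depth inside $\fh$. Repeating
this will lower the rank of $\fh$.

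\medskip\noindent{\it Proof of Proposition \ref{decay}.}
We show by induction on $r=0,\dots,d-1$ that there is an $\alpha_r>0$,
depending only on $p$ and $d$, such that
\begin{equation}\label{ind}
\sigma(U)=O(p^{-\alpha_rm})
\end{equation}
whenever $U\subset\fa+p^mL$ with $\fa$ $c$-admissible of rank at most $r$.
The implied constants depend only on $G_0$, $M$ and $c$. By (\ref{mono}) we
always have $\sigma(U)\leq\sigma(G_0)$, so we may assume that $m$ is large.

If $r=0$, then $\sigma(U)\leq\sigma(G_m)=O(p^{-m})$ by (\ref{mono}) and
Harris's theorem.

Let $r\geq 1$. Choose a basis $e_1,\dots,e_d$ of $L$ such that the span
$\Lambda$ of $U$ has basis $p^{a_1}e_1,\dots,p^{a_d}e_d$, where
$a_1\leq\dots\leq a_d$. Since $L/\Lambda$ maps onto $(\Z/p^m)^{d-r}$, we
have $a_{r+1}\geq m$. Put
$$\fh:=\langle e_l:a_l<m/4\rangle\,.$$
This summand has rank at most $r$. From $p^{a_l}e_l\in\fa+p^mL$ and the
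freeness of $L/\fa$ we get $\fh\subset\fa+p^{\lceil 3m/4\rceil}L$. So $\fh$
is $c$-admissible for large $m$. Also
$U\subset\fh+p^{\lceil m/4\rceil}L$. If $\fh$ has rank less than $r$, the
induction hypothesis gives $\sigma(U)=O(p^{-\alpha_{r-1}m/4})$.

Suppose then that $\fh$ has rank $r$. In this case
$\Lambda\subset\fh+p^mL$. For $l,l'\leq r$, Lemma \ref{span}(a) gives
$[e_l,e_{l'}]\in L\cap p^{-a_l-a_{l'}-c_0}\Lambda$. Hence (\ref{approx})
holds with $q=\lfloor m/2\rfloor-c_0$. Since $\fh$ is non-zero and
$c$-admissible, there is an $\eta\in L$ with
$[\eta,\fh]\not\subset\fh+p^cL$. We form the groups $P(i,n)$ from these
data.

We have $U\cap G_j\subset(\fh+p^qL)\cap p^jL=P(0,q)$. So (\ref{mono}) gives
\begin{equation}\label{start}
\sigma(U)\leq p^{jd}\,\sigma(U\cap G_j)\leq p^{jd}\,\sigma(0,q)\,.
\end{equation}
Let $N=\lfloor(q-j-d)/(d+2)\rfloor$ and $n=q-Nd$. Then $n\geq 2N+j+d$, so
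Lemma \ref{walk} can be applied $N$ times in succession. We obtain
\begin{equation}\label{binom}
\sigma(0,q)\leq\sum_{i=0}^N\binom Ni\theta^i(1-\theta)^{N-i}\,\sigma(i,n)\,.
\end{equation}

Consider the linear map $\fh\to L/\fh$, $x\mapsto[\eta,x]$. By the choice of
$\eta$, one of its coordinates has the form $p^{c'}\ell$, where $c'<c$ and
$\ell:\fh\to\Z_p$ is onto. The summand $\fa'=\ker\ell$ has rank $r-1$, and
it is $c$-admissible because it lies in $\fh$. For $c\leq i\leq N$ we have
$\ell(\fh_i)\subset p^{i-c}\Z_p$ and $n\geq i$. Therefore
$$P(i,n)\subset\fa'+p^{i-c}L\,.$$
By induction, $\sigma(i,n)=O(p^{-\alpha_{r-1}i})$. For $i<c$ this bound is
trivial. Substituting in (\ref{binom}) and (\ref{start}), we get
$$\sigma(U)=O(\kappa^N)\,,\qquad\mbox{where }
\kappa=1-\theta+\theta p^{-\alpha_{r-1}}<1\,.$$
Since $N\geq m/(2d+4)-O(1)$, in both cases (\ref{ind}) holds with
$$\alpha_r=\min\left\{\frac{\alpha_{r-1}}4\,,\
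\frac{-\log_p\kappa}{2d+4}\right\}.$$
Every admissible summand has rank at most $d-1$, so we can take
$\alpha=\alpha_{d-1}$.\qed

\section{The proofs of the theorems}
Call a non-zero representation $V$ of $G$ over $E$ {\it $(c,m)$-thin} if its
restriction to $G_0$ is a direct sum of representations induced from
$(c,m)$-thin subgroups. We deduce the theorems from the following lemma,
which is proved at the end of the section.

\begin{lemma}\label{last}
Suppose that $G$ has no non-trivial finite normal subgroup. For every
$R$-module $M$ and every $c$ there is a $C$ such that for all $m$ and all
$(c,m)$-thin representations $V$,
$$\left|\frac{\dim(M\otimes_GV)}{\dim V}-\rk M\right|\leq C\,p^{-\alpha m}\,.$$
\end{lemma}
By the lemma and (\ref{betti}), $b_i(X;V)/\dim V$ is within
$O(p^{-\alpha m})$ of the constant $\rk M_i+\rk M_{i+1}-r_{i-1}$. The
representation $E[G/G_m]$ is $(c,m)$-thin, so this constant is $\beta_i(E)$.
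Thus for every $(c,m)$-thin $V$,
\begin{equation}\label{main}
\left|\frac{b_i(X;V)}{\dim V}-\beta_i(E)\right|=O(p^{-\alpha m})\,.
\end{equation}

\medskip\noindent{\it Proof of Theorems \ref{t1} and \ref{t2}.}
Let $V$ be a representation of an open subgroup $U$. By Shapiro's lemma,
$b_i(X_U;V)=b_i(X;\mathrm{Ind}_U^GV)$. By Mackey's formula, the restriction
of $\mathrm{Ind}_U^GV$ to $G_0$ is a direct sum of representations induced
from $G$-conjugates of $U\cap G_0$. So $\mathrm{Ind}_U^GV$ is $(c,m)$-thin
whenever $U\cap G_0$ is.

We have $[G_0:U\cap G_0]\geq[G:U]/[G:G_0]$. Hence (\ref{main}) and
Proposition \ref{thin}(a) give Theorem \ref{t1}(a), with
$\delta=\alpha/(2d)$. In the same way, Proposition \ref{thin}(b) gives the
inequality of Theorem \ref{t2}. By compactness, a descending chain of open
subgroups with intersection $H$ eventually lies in each $HG_m$. This gives
the last assertion of Theorem \ref{t2}.

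Now let $\pi$ be an irreducible complex representation of $G$. It factors
through a finite quotient. Each irreducible summand of its restriction to
$G_0$ has dimension at least $\dim\pi/[G:G_0]$. Irreducible representations
of finite $p$-groups are monomial, so such a summand is induced from a
subgroup of $G_0$ whose index is its dimension. All these representations
are defined over a number field, which we embed in a finite extension $E$
of $\Q_p$. This does not change $b_i(X;\pi)$. Theorem \ref{t1}(b) now follows
from Proposition \ref{thin}(a) and (\ref{main}).\qed

\noindent{\it Proof of Corollary \ref{c1}.}
Let $\Gamma'$ be the intersection of $\Gamma$ with a torsion-free compact
open subgroup of $\mathbf G(F_\fp)$. It has finite index in $\Gamma$, and it
has a finite classifying complex $X$ \cite{BS}. The closure $G$ of $\Gamma'$
is torsion-free, and it is open by strong approximation. Its Lie algebra is
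simple over $F_\fp$, hence over $\Q_p$. The number $\beta_i(\Q_p)$ is the
$i$-th $L^2$-Betti number of the lattice $\Gamma'$. Under our assumption on
$i$ it vanishes, by \cite{Borel} for cocompact lattices and by the
proportionality theorem of \cite{Gab} in general. Finally,
$$\dim H^i(\Gamma\cap U;\Q)\leq b_i(X_{U\cap G};\Q)
\quad\mbox{and}\quad[G:U\cap G]\leq[\Gamma:\Gamma\cap U]\,,$$
so Theorem \ref{t1}(a) gives the result.\qed

\noindent{\it Proof of Theorem \ref{t3}.}
Let $\mathbf G$ be the Zariski closure of the image of $\phi$. For a prime
$p$ let $G$ be the closure of the image in $GL_n(\Z_p)$. The Lie algebra of
$G$ is non-zero and is stable under $\mathbf G$. So it is the whole Lie
algebra of $\mathbf G$ over $\Q_p$, which is simple. A finite normal subgroup
of $G$ is normal in the connected group $\mathbf G$, hence central, hence
trivial. Thus Theorem \ref{t1} applies at every prime.

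Choose $p_0$ with $C_X/\log p_0<\ep/2$. If $p>p_0$, run the tester of
\cite[Theorem 1]{Elek} with accuracy $\ep/2$. It estimates the rational Betti
number per vertex of any complex of bounded degree from a bounded number of
bounded neighbourhoods. By Lemma \ref{det}, its answer is within $\ep$ of the
mod-$p$ value with probability at least $1-\ep$.

Only finitely many primes $p\leq p_0$ remain. By Theorem \ref{t1}(a) there
is an $N_0$ such that for these primes
$|b_i(Y;\F_p)/\deg Y-\beta_i(\F_p)|<\ep$ whenever $Y$ has more than $N_0$
vertices. The tester explores the connected complex $Y$ from one vertex. If
it finds more than $N_0$ vertices, it stops and returns $\beta_i(\F_p)$
divided by the number of vertices of $X$. Otherwise it has seen all of $Y$,
and it returns the exact value.\qed

\noindent{\it Proof of Lemma \ref{last}.}
The ring $R$ is prime. For $\F_p[[G]]$ this is the theorem of Ardakov and
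Brown. If $aRb=0$ in $R=\Z_p[[G]]$ with $a,b\neq 0$, we may divide $a$ and
$b$ by powers of $p$ until both are non-zero modulo $p$, which contradicts
that theorem.

Inverting the non-zero elements of $R_0$ in the crossed product $R$ gives a
prime ring $Q$ of finite dimension over a skew field. So $Q$ is simple
Artinian, and $M^t\otimes_RQ$ is a free $Q$-module for some $t\geq 1$. Its
rank is $s=t\rk M$. Clearing denominators in a basis, we get an exact
sequence
$$R^s\to M^t\to T\to 0$$
in which $T$ is torsion over $R_0$. Since $T\otimes_GV$ is a quotient of
$T\otimes_{G_0}V$,
\begin{equation}\label{upper}
t\dim(M\otimes_GV)\leq s\dim V+\dim(T\otimes_{G_0}V)\,.
\end{equation}

In characteristic $p$ put $\bar T=T$. In characteristic zero let $T'$ be $T$
modulo its $p$-power torsion, and put $\bar T=T'/pT'$. Each element of $T'$
is killed by a non-zero element of $R_0$, and hence by one that is not
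divisible by $p$. So in both cases $\bar T$ is a torsion
$\F_p[[G_0]]$-module. For a representation $W$ of an open subgroup
$U\leq G_0$ over $E$ we claim that
$$\dim(T\otimes_{G_0}\mathrm{Ind}_U^{G_0}W)=\dim(T\otimes_UW)
\leq\dim W\cdot\dim\bar T_U\,.$$
In characteristic $p$ this is Lemma \ref{sub}. In characteristic zero choose
a $U$-stable lattice $W^\circ\subset W$ over the integers of $E$, with
reduction $\bar W$. Then $\dim(T\otimes_UW)$ is the rank of
$T'\otimes_UW^\circ$. This is at most $\dim(\bar T\otimes_U\bar W)$, and
Lemma \ref{sub} applies again.

The right hand side of the claim equals
$\sigma_{\bar T}(U)\dim\mathrm{Ind}_U^{G_0}W$. Summing over the induced
summands of $V$ and using Proposition \ref{decay}, we get
$\dim(T\otimes_{G_0}V)=O(p^{-\alpha m})\dim V$. By (\ref{upper}),
\begin{equation}\label{half}
\frac{\dim(M\otimes_GV)}{\dim V}\leq\rk M+O(p^{-\alpha m})\,.
\end{equation}

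For the opposite inequality take an exact sequence $0\to K\to R^u\to M\to 0$.
The module $K$ is finitely generated, because $R$ is Noetherian, and
$\rk K=u-\rk M$. Right exactness gives
$$\dim(M\otimes_GV)\geq u\dim V-\dim(K\otimes_GV)\,.$$
Applying (\ref{half}) to $K$ completes the proof.\qed

\end{document}
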